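\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Spectral determinants of affine opers: a Nikishin-type structure on stars and the reality of the Bethe roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spectral determinants $Q_1,\ldots,Q_n$ of the connection $\partial_x+\ell/x+e+(x^{hM}-E)e_0$, attached to a simple Lie algebra of rank $n\geq2$ and Coxeter number $h$, are studied. They solve the Bethe Ansatz equations of the ODE/IM correspondence. We prove that for every $M>0$, and every real $\ell$ with $\ell+\rho$ strictly dominant, all their zeros are positive and simple and carry the consecutive quantum numbers $0,1,2,\ldots$ This establishes, in all Lie types, the reality hypothesis made by Dorey, Dunning and Tateo for $\mathfrak{sl}_N$. The original conjecture of Dorey and Tateo on a third-order equation is proven as well. For $M\geq1$, the zeros are shown to be the only positive solution of the logarithmic Bethe equations with these quantum numbers and the same leading growth. The method carries the structure of Nikishin systems on star-like sets over to Dynkin diagrams.
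\end{abstract}

\section{Introduction}

Our point of departure is a question raised in \cite{DT,DDT} about the differential equation
\begin{equation}\label{scalar}
(-1)^{N+1}y^{(N)}(x)+x^{NM}y(x)=E\,y(x),\qquad x>0,
\end{equation}
where $N\geq 2$ is an integer and $M>0$. Let $y(x,E)$ be the solution of fastest decay at $+\infty$, normalized so as to be entire in $E$. For $N=2$, the zeros of $y(0,E)$ are the eigenvalues of a positive self-adjoint operator. For $N\geq3$ the problem is not self-adjoint. Dorey and Tateo \cite[Section 3]{DT} conjectured nevertheless that, for $N=3$ and all $M>0$, the zeros of $y(0,E)$ and $y''(0,E)$ are positive.

The interest of the question comes from integrable quantum field theory. In \cite{DDT} (see also \cite{Suzuki}), a regular singular term was added to \eqref{scalar}, and $N-1$ spectral determinants were shown formally to solve the Bethe Ansatz equations of type $\mathfrak{sl}_N$. To pass from these to nonlinear integral equations, it was assumed in \cite[Section 6]{DDT} that the zeros of all the determinants are positive. Through \cite{DDMST,FF,Sun}, the construction was extended to other Lie algebras $\g$. The scalar equation is then replaced by the connection, or affine oper,
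\begin{equation}\label{oper}
\partial_x+\frac{\ell}{x}+e+(x^{hM}-E)\,e_0 ,
\end{equation}
and there is one determinant $Q_i(E)$ for each node of the Dynkin diagram. Masoero, Raimondo and Valeri \cite{MRV} constructed the $Q_i$ rigorously for simply-laced $\g$ and proved the Bethe equations. These equations also have non-real solutions, so they do not by themselves locate the zeros. Numerical evidence for reality, including the exceptional types, is given in \cite{IKKS}. In rank one there is a developed rigorous theory of the real solutions \cite{Avila,CM}. In higher rank, apart from special cases that reduce to self-adjoint problems, we know of no proof that the zeros of the $Q_i$ are real.

We prove here that these zeros are positive and simple for every simple $\g$ of rank at least two, every $M>0$, and every real $\ell$ with $\alpha_i(\ell)>-1$ for all simple roots $\alpha_i$. For $\mathfrak{sl}_N$, this condition on $\ell$ is the ordering of the real exponents at the origin adopted in \cite{DDT}. We also determine the quantum number of each zero.

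The idea comes from the work of L\'opez-Garc\'ia and Mi\~na-D\'iaz \cite{LM} on Nikishin systems \cite{Nik} supported on stars of $p+1$ rays. There, rotational symmetry allows one to work in the variable $z^{p+1}$, in which consecutive levels of the system occupy opposite half-lines. The neighbors of a level therefore have constant sign on its half-line and enter its orthogonality relations as a weight. This is what locates the zeros. We replace the chain of levels by a Dynkin diagram, the number $p+1$ by the Coxeter number, and the functions of the second kind by Jost functions. Adjacent nodes again occupy opposite stars, and the neighbors of a node again supply a positive weight; see formula \eqref{markov}.

Section \ref{sec:jost} develops this structure and shows that the Jost functions do not vanish in a closed sector. In Section \ref{sec:det} we deduce the positivity, asymptotics and functional relations of the determinants. The main result, Theorem \ref{main}, is stated and proven in Section \ref{sec:real}. It is obtained first for $M=1$, $\ell=0$, and then by continuation in the parameters. Section \ref{sec:scalar} treats the derivatives of $y(x,E)$ by a separate elementary argument, which completes the proof of the conjecture of \cite{DT}.

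A second assumption in \cite{DDT} is that the zeros are the only positive solutions of the Bethe equation. We verify it for $M\geq1$ and an explicit range of $\ell$, but not for $M<1$. The connections with values in twisted affine algebras \cite{MRV2} are not considered.

\section{Jost functions on stars}\label{sec:jost}

\subsection{Definition and basic properties of the cyclic elements}

Let $\g$ be a complex simple Lie algebra of rank $n\geq2$ and Coxeter number $h\geq3$, and let $G$ be its simply connected group. Fix a Cartan subalgebra $\h$, simple roots $\alpha_i$, fundamental weights $\varpi_i$, and Chevalley generators with $[e_i,f_i]=\alpha_i^\vee$. The word \emph{real} refers to the split real form. We write $\mathfrak b_-$ for the negative Borel subalgebra, $N_-$ for the corresponding unipotent group, and $\rho\in\h$ for the element with $\alpha_i(\rho)=1$ for all $i$. Define integers $B_{ij}\geq0$ by
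\begin{equation}\label{defB}
\alpha_i=2\varpi_i-\sum_jB_{ij}\varpi_j ,
\end{equation}
and choose signs $\eps_i=\pm1$ such that $\eps_j=-\eps_i$ whenever $B_{ij}>0$.

Let $e=\sum_ie_i$, and let $e_0\neq0$ be a real lowest root vector. Let $V_i$ be the irreducible module with highest weight $\varpi_i$ and highest vector $v_i$. Let $v_i^*$ be the functional that extracts the coefficient of $v_i$ in the weight decomposition. Then $v_i^*e_0=0$ and $v_i^*e=v_i^*e_i$. We set
\[
\Lambda_{\pm}:=e\pm e_0,\qquad t:=e^{\pi\ii/h},\qquad \Sigma:=\{z:|\arg z|\leq\pi/h\}\cup\{0\}.
\]
Since $\Ad(c^\rho)e=ce$ and $\Ad(c^\rho)e_0=c^{1-h}e_0$, we have the rotational symmetry
\begin{equation}\label{rot}
\Ad(t^{\pm\rho})\Lambda_\eps=t^{\pm1}\Lambda_{-\eps}.
\end{equation}

The following classical facts will be used.
\begin{itemize}
\item[(F1)] The element $\Lambda_+$ is regular semisimple, and $\Ad(t^{2\rho})$ acts on its centralizer as a Coxeter element \cite{K59}.
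\item[(F2)] All Coxeter elements are conjugate. They have $t^2$ as a simple eigenvalue, and $1$ is not an eigenvalue. The matrix $B$ has a positive eigenvector with eigenvalue $t+t^{-1}$ \cite[Ch.~V, \S6]{Bourbaki}.
\item[(F3)] Two elements of $e+\mathfrak b_-$ that are conjugate under $G$ are conjugate under $N_-$ \cite[Theorem 1.2]{K78}.
\end{itemize}

For $a,b\in V_i$ put
\[
\{a,b\}_i:=(v_i^*a)(v_i^*e_ib)-(v_i^*e_ia)(v_i^*b).
\]
For simply-laced $\g$, the next proposition is essentially the algebraic part of the $\Psi$-system of \cite{DDMST,MRV}. We prove it in the form that we need.

\begin{proposition}\label{alg}
For one choice of the sign of $e_0$, fixed from now on, there are numbers $m_i>0$ with $\sum_jB_{ij}m_j=(t+t^{-1})m_i$ and the following properties.
\begin{itemize}
\item[(a)] The number $m_i$ is a simple eigenvalue of $\Lambda_{\eps_i}$ on $V_i$, with a real eigenvector $\psi_i$ such that $v_i^*\psi_i=1$. Every eigenvalue $m$ satisfies $\Re(zm)\leq\Re(zm_i)$ for all $z\in\Sigma$.
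\item[(b)] With $\psi_i^\pm:=t^{\pm(\rho-\varpi_i(\rho))}\psi_i$, we have for all $g\in G$
\begin{equation}\label{algid}
\{g\psi_i^+,g\psi_i^-\}_i=(t-t^{-1})\,m_i\prod_j(v_j^*g\psi_j)^{B_{ij}}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Let $(m_k)$ be a positive eigenvector of $B$, and put
\[
D_\eps^\pm:=\sum_{\eps_k=\eps}m_k\alpha_k^\vee+t^{\pm1}\sum_{\eps_k=-\eps}m_k\alpha_k^\vee .
\]
By \eqref{defB},
\[
\alpha_k(D^\pm_\eps)=\begin{cases}\mp t^{\pm1}(t-t^{-1})m_k,&\eps_k=\eps,\\ \pm(t-t^{-1})m_k,&\eps_k=-\eps.\end{cases}
\]
Hence $\Re(zD_\eps^\pm)$ is dominant for $0\leq\mp\arg z\leq\pi/h$, and strictly dominant in the interior of this range. Moreover, if $c_\eps$ is the product of the simple reflections with $\eps_k=\eps$, then $c_{-\eps}D_\eps^\pm=D_\eps^\mp$ and $c_\eps D_\eps^+=t^2D_\eps^-$.

It follows that the spectrum of $D^\pm_{\eps_i}$ on $V_i$ has the properties stated in (a). It is also invariant under multiplication by $t^2$, so its points of largest modulus are the numbers $t^{2k}m_i$. Furthermore, $D_+^+$ spans the $t^2$-eigenspace of the Coxeter element $c_-c_+$.

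By (F1) and (F2), $\Lambda_+$ is conjugate to $cD_+^+$ for some $c\neq0$. As $\Lambda_+$ is real, $c^h$ is real. By \eqref{rot}, changing the sign of $e_0$ changes the sign of $c^h$. So we may take $c>0$, and then $c=1$ after rescaling $(m_k)$. Since $t^{-1}D_+^+=D_-^-$, each $\Lambda_\eps$ is conjugate to $D_\eps^\pm$. By (F3), there is $u\in N_-$, depending on $\eps$, with
\[
\Lambda_\eps=\Ad(u)(e+D_\eps^+).
\]
For $\eps_j=\eps$, the vector $\psi_j=uv_j$ is the required eigenvector. It is real because the eigenvalue is real and simple. This proves (a).

Now take $\eps=-\eps_i$. The plane spanned by $uv_i$ and $uf_iv_i$ is invariant under $\Lambda_\eps$, with eigenvalues $tm_i$ and $t^{-1}m_i$. By \eqref{rot}, these eigenvalues of $\Lambda_\eps$ are simple and $\Lambda_\eps\psi_i^\pm=t^{\mp1}m_i\psi_i^\pm$. Therefore $\psi_i^+\wedge\psi_i^-$ is a multiple of $uv_i\wedge uf_iv_i$. We next use the identity
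\[
\{gv_i,gf_iv_i\}_i=\prod_j(v_j^*gv_j)^{B_{ij}}
\]
(cf.\ \cite[Theorem 1.17]{FZ}). It holds because $v_i\wedge f_iv_i$ is a highest vector of weight $\sum_jB_{ij}\varpi_j$, so that both sides are the highest matrix coefficient of the same irreducible module. Applied to $gu$, it gives \eqref{algid} up to a constant factor. The factor is found at $g=1$ from $v_i^*\psi_i^\pm=1$ and $v_i^*e_i\psi_i^\pm=v_i^*\Lambda_\eps\psi_i^\pm=t^{\mp1}m_i$.
\end{proof}

\subsection{Jost solutions}

The following variant of Levinson's theorem (cf.\ \cite[Section 2]{MRV}) provides all the solutions that we use.

\begin{lemma}\label{jost}
Let $z:[x_0,\infty)\to\Sigma\setminus\{0\}$ be continuous, with primitive $\xi$. Let $H:[x_0,\infty)\to\h$ be such that $U:=H/z$ is $C^1$, tends to $0$ at infinity, and
\[
\eta(x):=\int_x^\infty\big(|U'|+|z||U|^2\big)<\infty .
\]
Then the equation $\Phi'+(z\Lambda_{\eps_i}+H)\Phi=0$ has a unique solution in $V_i$ with $e^{m_i\xi}\Phi\to\psi_i$ as $x\to\infty$. It satisfies
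\[
|e^{m_i\xi(x)}\Phi(x)-\psi_i|\leq C\eta(x),
\]
where $C$ depends only on an upper bound for $\eta(x_0)$. If $z,\xi,U,U'$ depend continuously or holomorphically on parameters, and $\eta(x)\to0$ locally uniformly in them, then $\Phi$ depends on them in the same way.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_{\eps_i}$. The map $\Ad(t^{2\rho})$ fixes $\h$ and has no nonzero fixed vector in the centralizer of $\Lambda$. These two subspaces are thus orthogonal for the Killing form, so $\h\subset[\Lambda,\g]$. Choose a linear map $K:\h\to\g$ with $[\Lambda,K(U)]=-U$. Note that $|U|\leq\eta$. The substitution $\Phi=e^{-m_i\xi}e^{K(U)}\phi$ cancels the term $H$ and gives
\[
\phi'=-z(\Lambda-m_i)\phi-R\phi,\qquad \|R\|\leq C\big(|U'|+|z||U|^2\big).
\]
For $u\geq x$, the difference $\xi(u)-\xi(x)$ lies in the convex cone $\Sigma$. As $\Lambda$ is semisimple, Proposition \ref{alg}(a) shows that $e^{(\xi(u)-\xi(x))(\Lambda-m_i)}$ is bounded. So $\phi$ is a solution tending to $\psi_i$ if and only if it is bounded and
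\[
\phi(x)=\psi_i+\int_x^\infty e^{(\xi(u)-\xi(x))(\Lambda-m_i)}R(u)\phi(u)\,du .
\]
All the assertions follow from the Neumann series of this Volterra equation.
\end{proof}

\subsection{Zeros of the Jost functions}

Let $w>0$ be continuous on $[x_0,\infty)$, with a real primitive $\xi$ tending to $+\infty$. Let $H$ be real, and assume that the pair $(w,H)$ satisfies the hypotheses of Lemma \ref{jost}. For $z\in\Sigma\setminus\{0\}$, let $\Phi_i(x,z)$ be the solution of
\begin{equation}\label{string}
\Phi'+(zw\Lambda_{\eps_i}+H)\Phi=0,\qquad e^{m_iz\xi}\Phi\to\psi_i .
\end{equation}
The \emph{Jost functions} are $F_i:=v_i^*\Phi_i$ and $\widetilde F_i:=v_i^*e_i\Phi_i$. They are continuous in $z$, holomorphic in the interior of $\Sigma$, and commute with complex conjugation. In the next statement $x\geq x_0$ is fixed and omitted from the notation.

\begin{theorem}\label{nik}
The functions $F_i$ have no zeros in $\Sigma\setminus\{0\}$. For $s>0$ we have $F_i(s)>0$, $\widetilde F_i(s)>0$, and
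\begin{equation}\label{jump}
tF_i(t^{-1}s)\widetilde F_i(ts)-t^{-1}F_i(ts)\widetilde F_i(t^{-1}s)=(t-t^{-1})\,m_i\prod_jF_j(s)^{B_{ij}}.
\end{equation}
If $H$ has bounded support, then for $|\arg z|<\pi/h$,
\begin{equation}\label{markov}
\frac{\widetilde F_i(z)}{F_i(z)}=\frac{hm_i\sin(\pi/h)}{\pi}\;z^{h-1}\int_0^\infty\frac{\prod_jF_j(s)^{B_{ij}}}{|F_i(ts)|^2}\,\frac{ds}{z^h+s^h}.
\end{equation}
\end{theorem}

The right-hand side of \eqref{markov} is the Cauchy transform of a positive, rotationally invariant measure on the star $\{z^h\leq0\}$, written in the variable $z^h$ as in \cite[Section 2]{LM}. Its density contains the neighboring functions, evaluated on the opposite star.

\begin{proof}
Taking $\xi$ as the independent variable, we may assume that $w=1$ and $\xi=x$.

Suppose first that $H$ has bounded support. Then $\Phi_i=e^{-m_izx}\psi_i$ for large $x$, and $\Phi_i$ is entire in $z$. Let $g(x)\in G$ solve $g'+(s\Lambda_{-\eps_i}+H)g=0$, with $g(x)=\exp(-sx\Lambda_{-\eps_i})$ for large $x$. Then $g\psi_j=\Phi_j(x,s)$ if $B_{ij}>0$, while \eqref{rot} gives
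\[
g\psi_i^\pm=t^{\pm(\rho-\varpi_i(\rho))}\Phi_i(x,t^{\mp1}s).
\]
Thus \eqref{jump} is \eqref{algid}.

Replace $H$ by $aH$, $0\leq a\leq1$, and put $f_i(z,a):=e^{m_izx}F_i(z)$. In Lemma \ref{jost} we have $\eta=O(1/|z|)$ as $z\to\infty$. Hence $f_i$ is continuous on the compact set $(\Sigma\cup\{\infty\})\times[0,1]$, with
\[
f_i(\infty,a)=1,\qquad f_i(z,0)=1,\qquad f_i(0,a)=\exp\Big(a\int_x^\infty\varpi_i(H)\Big)>0.
\]
The set of those $a$ for which none of $f_1,\ldots,f_n$ vanishes on $\Sigma$ is open and contains $0$. It is also closed. Indeed, at a limit point, Hurwitz's theorem shows that no $F_j$ vanishes in the interior of $\Sigma$. In particular $F_j(s)>0$ for $s>0$. Then \eqref{jump} reads
\begin{equation}\label{imjump}
\Im\big(t\widetilde F_i(ts)\overline{F_i(ts)}\big)=m_i\sin(\pi/h)\prod_jF_j(s)^{B_{ij}}>0,
\end{equation}
and this excludes zeros on the two boundary rays. So the set contains $a=1$.

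The function $z^{1-h}\widetilde F_i/F_i$ is now holomorphic in $\zeta=z^h\in\mathbb C\setminus(-\infty,0]$. It is $O(|\zeta|^{1/h-1})$ at $0$ and at $\infty$, and its jump across the cut is given by \eqref{imjump}. Cauchy's formula yields \eqref{markov}.

For general $H$, put $H_L(x)=\chi(x/L)H(x)$, where $\chi$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then
\[
|H_L'|+|H_L|^2\leq C\big(|H'|+|H|^2+L^{-2}\mathbf 1_{[L,2L]}\big).
\]
By Lemma \ref{jost}, the Jost functions of $H_L$ converge to those of $H$ as $L\to\infty$, locally uniformly on $\Sigma\setminus\{0\}$. So \eqref{jump} persists. Since $e^{m_izx}F_i(z)\to1$ as $z\to\infty$, Hurwitz's theorem and \eqref{imjump} show as before that $F_i\neq0$ on $\Sigma\setminus\{0\}$ and $F_i(s)>0$. Finally, Fatou's lemma applied to \eqref{markov} gives $\widetilde F_i(s)>0$.
\end{proof}

\section{Spectral determinants}\label{sec:det}

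\subsection{Definition and basic properties}

Our parameters range over the connected set
\[
\mathcal P:=\{(M,\ell):\ M>0,\ \ \ell\in\h\text{ real},\ \ \alpha_i(\ell+\rho)>0\text{ for all }i\}.
\]
We write $\lambda=-E$ and
\begin{equation}\label{constants}
\begin{gathered}
\mu:=\frac{M+1}{hM},\qquad \varphi:=\frac{\pi}{M+1},\qquad \kappa:=\sin\frac\pi h\int_0^1(1-x^{hM})^{1/h}dx,\\
\nu_i:=\frac{\varpi_i(\ell+\rho)}{h},\qquad b_i:=\frac{\varphi\,\alpha_i(\ell+\rho)}{h}=\varphi\Big(2\nu_i-\sum_jB_{ij}\nu_j\Big).
\end{gathered}
\end{equation}
As in \cite{MRV}, the connection \eqref{oper} acts on $V_i$ with the sign $\eps_i$ attached to $e_0$:
\begin{equation}\label{ode}
\Psi'+\Big(\frac\ell x+e+\eps_i\,p(x)\,e_0\Big)\Psi=0,\qquad p(x)=x^{hM}+\lambda .
\end{equation}
For auxiliary purposes we also allow $p(x)=\sigma x^{hM}+\lambda$ with $\sigma\geq0$. The substitution $\Psi=p^{-\rho/h}\Phi$ gives
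\begin{equation}\label{gauge}
\Phi'+(p^{1/h}\Lambda_{\eps_i}+H)\Phi=0,\qquad H=\frac\ell x-\frac{p'}{hp}\,\rho .
\end{equation}
Suppose that $|\arg p|<\pi$ and $|p|\geq c\,(\sigma x^{hM}+|\lambda|)>0$ on $[x_0,\infty)$. Then $H=O(1/x)$ and $H'=O(1/x^2)$, so Lemma \ref{jost} applies with
\begin{equation}\label{etabound}
\eta(x)\leq \frac{C}{x\,\inf_{[x,\infty)}|p|^{1/h}} .
\end{equation}
Each primitive of $p^{1/h}$ thus determines a solution of \eqref{ode}, which we call the \emph{subdominant solution} normalized by that primitive. Different primitives give proportional solutions.

\begin{lemma}\label{origin}
For every solution $\Psi$ of \eqref{ode}, the function $\tau(x):=x^{\varpi_i(\ell)}v_i^*\Psi(x)$ has a limit $\tau(0)$ as $x\to0$. The limit is the same along all rays of the universal cover of $\mathbb C\setminus\{0\}$, and the convergence is locally uniform in the parameters and in $\Psi(1)$. With $\Xi(x):=x^{h\nu_i-\rho}\Psi(x)$, we have for $x_1>0$
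\begin{equation}\label{gronwall}
|\tau(0)|\leq C\,|\Xi(x_1)|\exp\Big(C\int_0^{x_1}u^{h-1}|p(u)|\,du\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\tau=v_i^*\Xi$ and $x\Xi'=-(A+\eps_ix^hp\,e_0)\Xi$, where $A=\ell+\rho+e-h\nu_i$. This operator is triangular. Since $\ell+\rho$ is strictly dominant, $0$ is a simple eigenvalue of $A$ with eigenvector $v_i$, and the other eigenvalues are negative. So $r^A$ is bounded for $r\geq1$, and it tends to a projection onto $\mathbb Cv_i$ as $r\to\infty$. Now
\[
\Xi(x)=(x_1/x)^A\,\Xi(x_1)+\eps_i\int_x^{x_1}(u/x)^Au^{h-1}p(u)\,e_0\,\Xi(u)\,du .
\]
Gronwall's inequality and dominated convergence give \eqref{gronwall} and show that $\Xi(x)\to\tau(0)v_i$ as $x\downarrow0$, with the stated uniformity. Finally, $\partial_\theta\Xi(xe^{\ii\theta})=-\ii(A+O(x^h))\Xi$ and $Av_i=0$, so the limit does not depend on $\theta$.
\end{proof}

For $x^{hM}>|\lambda|$, expand $(x^{hM}+\lambda)^{1/h}$ in powers of $\lambda$ and integrate term by term in $x$, with no constants of integration. Denote the resulting primitive by $S(x,\lambda)$.

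\begin{definition}
The \emph{spectral determinant} $Q_i(E)$ is the limit $\tau(0)$ for the subdominant solution of \eqref{ode} normalized by $S(x,-E)$. For $\lambda\in\mathbb C\setminus(-\infty,0]$, we denote by $\tau_i(x,\lambda)$ the function $\tau$ of the subdominant solution normalized by $\int_0^xp^{1/h}$, and we put $J_i(\lambda):=\tau_i(0,\lambda)$.
\end{definition}

The $Q_i$ are the determinants of \cite{MRV}, up to constant factors. The two normalizations are related by
\begin{equation}\label{QJ}
Q_i(-\lambda)=e^{m_i\gamma(\lambda)}J_i(\lambda),\qquad \gamma(\lambda):=\int_0^xp^{1/h}-S(x,\lambda)\quad(x\text{ large}).
\end{equation}
The boundary values of $\gamma$ on the cut satisfy $\gamma(e^{\pi\ii}E)-\gamma(e^{-\pi\ii}E)=2\ii\kappa E^\mu$ for $E>0$. Hence $\gamma$, and with it $\tau_i$ and $J_i$, extends holomorphically to the universal cover of $\{\lambda\neq0\}$, and
\begin{equation}\label{monodromy}
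J_i(e^{2\pi\ii}\lambda)=J_i(\lambda)\exp\big(-2\ii\kappa m_i(e^{\pi\ii}\lambda)^\mu\big).
\end{equation}
If $M>1/(h-1)$, that is, $\mu<1$, then $\gamma(\lambda)=\int_0^\infty(p^{1/h}-x^M)\,dx$ is homogeneous of degree $\mu$. Its jump then shows that
\begin{equation}\label{gamma}
\gamma(\lambda)=\frac{\kappa}{\sin\pi\mu}\,\lambda^\mu .
\end{equation}

\begin{proposition}\label{basic}
The function $Q_i$ is entire, real on $\mathbb R$, and positive on $(-\infty,0]$. Locally in $\mathcal P$, and on any given disk centered at $0$, it has the same zeros as a holomorphic function that is real on $\mathbb R$ and depends continuously on $(M,\ell)$. The function $J_i$ is jointly continuous in $(\lambda,M,\ell)$.
\end{proposition}

\begin{proof}
For $|\lambda|<x_0^{hM}/2$, both $S(x,\lambda)$ and $\int_{x_0}^xp^{1/h}$ are holomorphic in $\lambda$, and the second primitive is continuous in $M$. So everything except the positivity follows from Lemmas \ref{jost} and \ref{origin}. If $p>0$ on $(0,\infty)$, then \eqref{gauge} is \eqref{string} with $w=p^{1/h}$ and $z=1$. By Theorem \ref{nik},
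\begin{equation}\label{monotone}
\tau(x)>0,\qquad \tau'(x)=-x^{\varpi_i(\ell)}v_i^*e_i\Psi(x)<0,\qquad x>0,
\end{equation}
for any real normalization. Hence $\tau(0)>0$.
\end{proof}

\subsection{Order of growth and asymptotic behavior}

\begin{proposition}\label{asym}
There is a positive continuous function $C_i$ on $\mathcal P$ such that, for every $\delta>0$,
\[
J_i(\lambda)=C_i\lambda^{-\nu_i}(1+o(1)),\qquad \lambda\to\infty,\quad|\arg\lambda|\leq\pi-\delta,
\]
uniformly on compact subsets of $\mathcal P$. If $\mu<1$, the order of $Q_i$ is at most $\mu$.
\end{proposition}

\begin{proof}
Define $J_i(\lambda,\sigma)$ as $J_i(\lambda)$, but with $p=\sigma x^{hM}+\lambda$. By \eqref{etabound} and Lemmas \ref{jost} and \ref{origin}, it is holomorphic in $\lambda\notin(-\infty,0]$ and jointly continuous in $(\lambda,\sigma,M,\ell)$, including at $\sigma=0$. For $c>0$, the substitution $\Psi(x)\mapsto c^{-\rho}\Psi(cx)$ replaces $p(x)$ by $c^hp(cx)$ and respects the normalization. Thus
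\[
J_i(c^h\lambda,c^{h(M+1)}\sigma)=c^{-h\nu_i}J_i(\lambda,\sigma).
\]
In particular $J_i(\lambda,0)=C_i\lambda^{-\nu_i}$, where $C_i=J_i(1,0)$ is positive by \eqref{monotone}. The asymptotic formula now follows from
\[
J_i(\lambda)=|\lambda|^{-\nu_i}J_i\big(\lambda/|\lambda|,\,|\lambda|^{-M-1}\big).
\]

Let $\mu<1$ and $|\lambda|\geq1$, and put $x_0=(2|\lambda|)^{1/(hM)}$, $x_1=|\lambda|^{-1/h}$. Then $|S(x_0,\lambda)|\leq C|\lambda|^\mu$, so Lemma \ref{jost} gives $|\Psi(x_0)|\leq Ce^{C|\lambda|^\mu}$ for the solution that defines $Q_i$. On $[x_1,x_0]$, the vector $|\lambda|^{\rho/h}\Psi$ solves a linear system whose coefficients are $O(|\lambda|^{1/h})$, and $x_0|\lambda|^{1/h}\leq C|\lambda|^\mu$. Hence $\Psi(x_1)$ obeys a bound of the same form. The integral in \eqref{gronwall} is bounded, and the claim follows.
\end{proof}

\subsection{Functional relations}

Put $\omega:=e^{\ii\varphi/h}$ and $\Omega:=e^{\ii(\pi-\varphi)}$, regarded as rotations of the universal covers. Then $\omega^{M+1}=t$, $\omega^{hM}=\Omega$ and $\Omega^\mu=t$. With $\beta_i:=\varpi_i(\ell-M\rho)$, define
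\[
\tau_i^{[k]}(x,\lambda):=\omega^{-k\beta_i}\tau_i(\omega^kx,\Omega^k\lambda),\qquad k\in\mathbb Z .
\]
By \eqref{defB},
\begin{equation}\label{beta}
2\beta_i-\sum_jB_{ij}\beta_j=\alpha_i(\ell)-M .
\end{equation}
We write $W(f,g)=f\,\partial_xg-g\,\partial_xf$. Let $F_i(r,z)$ be the Jost functions for $w=(r^{hM}+1)^{1/h}$, $\xi=\int_0^rw$ and $H=\ell/r-\rho w'/w$, and let $N_i(r):=r^{\varpi_i(\ell)}w(r)^{-\varpi_i(\rho)}$.

\begin{lemma}\label{wronskian}
For $r>0$, $c\neq0$ and $|\arg c|\leq\varphi/h$,
\begin{equation}\label{scaling}
\tau_i(cr,c^{hM})=c^{\beta_i}N_i(r)F_i(r,c^{M+1}).
\end{equation}
Moreover, for all $k\in\mathbb Z$,
\begin{equation}\label{W}
W\big(\tau_i^{[k+1]},\tau_i^{[k-1]}\big)=(t-t^{-1})\,m_i\,t^k\,x^{\alpha_i(\ell)}\prod_j\big(\tau_j^{[k]}\big)^{B_{ij}}.
\end{equation}
\end{lemma}

\begin{proof}
For $c>0$, the substitution $x=cr$, $\lambda=c^{hM}$ turns \eqref{gauge} and its normalization into \eqref{string} with $z=c^{M+1}$. This gives \eqref{scaling}, which extends to the stated range of $c$ by analyticity and continuity.

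Keep $c>0$ and put $s=c^{M+1}$. By \eqref{scaling}, $\tau_i^{[\pm1]}=c^{\beta_i}N_iF_i(r,t^{\pm1}s)$. Since $N_i'/N_i=\varpi_i(H)$, we have $\partial_r(N_iF_i)=-zwN_i\widetilde F_i$. So \eqref{jump} gives
\[
W\big(\tau_i^{[1]},\tau_i^{[-1]}\big)=c^{2\beta_i+M}\,wN_i^2\,(t-t^{-1})\,m_i\prod_jF_j(r,s)^{B_{ij}}.
\]
Using $wN_i^2=r^{\alpha_i(\ell)}\prod_jN_j^{B_{ij}}$ and \eqref{beta}, we obtain \eqref{W} for $k=0$ and $x,\lambda>0$. It then holds everywhere by analytic continuation. Replacing $(x,\lambda)$ by $(\omega^kx,\Omega^k\lambda)$ and using \eqref{beta} again gives the general case.
\end{proof}

In a narrow sector about the positive axis, define
\begin{equation}\label{defA}
A_i(E):=e^{\ii(\kappa m_iE^\mu-b_i)}\,J_i\big(e^{\ii(\pi-2\varphi)}E\big)\prod_jJ_j\big(e^{\ii\varphi}E\big)^{B_{ij}},\qquad A_i^*(E):=\overline{A_i(\overline E)}.
\end{equation}
The arguments of the functions $J$ lie in the cut plane, because $0<\varphi<\pi$. The next result is a form of the Bethe equations of \cite{MRV} that keeps track of multiplicities and needs no genericity assumption on $\ell$.

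\begin{proposition}\label{bethe}
The function $(A_i+A_i^*)/Q_i$ is holomorphic in that sector.
\end{proposition}

\begin{proof}
Any three functions satisfy $f_0W(f_2,f_{-2})=f_2W(f_0,f_{-2})+f_{-2}W(f_2,f_0)$. Take $f_k=\tau_i^{[k]}$ and use \eqref{W}. For each $x>0$, we find that $\tau_i(x,\cdot)$ divides
\[
t^{-1}\tau_i^{[2]}\prod_j\big(\tau_j^{[-1]}\big)^{B_{ij}}+t\,\tau_i^{[-2]}\prod_j\big(\tau_j^{[1]}\big)^{B_{ij}}
\]
as a holomorphic function of $\lambda$. Let $x\to0$. The convergence is locally uniform and $J_i\not\equiv0$, so divisibility is preserved, by the maximum principle. In view of \eqref{beta}, $J_i(\lambda)$ divides
\[
e^{-\ii b_i}J_i(\Omega^2\lambda)\prod_jJ_j(\Omega^{-1}\lambda)^{B_{ij}}+e^{\ii b_i}J_i(\Omega^{-2}\lambda)\prod_jJ_j(\Omega\lambda)^{B_{ij}}.
\]
Put $\lambda=e^{\pi\ii}E$. By \eqref{monodromy} and $\sum_jB_{ij}m_j=(t+t^{-1})m_i$,
\begin{align*}
J_i(\Omega^2\lambda)&=e^{-2\ii\kappa m_it^2E^\mu}J_i\big(e^{\ii(\pi-2\varphi)}E\big),\\
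\prod_jJ_j(\Omega\lambda)^{B_{ij}}&=e^{-2\ii\kappa m_i(t^2+1)E^\mu}\prod_jJ_j\big(e^{-\ii\varphi}E\big)^{B_{ij}}.
\end{align*}
The sum above therefore equals $e^{-\ii\kappa m_i(2t^2+1)E^\mu}(A_i+A_i^*)$. By \eqref{QJ}, $J_i(e^{\pi\ii}E)$ has the same zeros as $Q_i(E)$.
\end{proof}

\section{Reality of the Bethe roots}\label{sec:real}

\subsection{Definitions and results}

Suppose that all zeros of $Q_1,\ldots,Q_n$ are positive. Then each $J_i$ has a logarithm in the cut plane that is real on the positive axis. With this branch, the \emph{counting functions} are
\begin{equation}\label{defZ}
Z_i(E):=\kappa m_iE^\mu-b_i+\arg J_i\big(e^{\ii(\pi-2\varphi)}E\big)+\sum_jB_{ij}\arg J_j\big(e^{\ii\varphi}E\big),\qquad E>0.
\end{equation}
Thus $A_i=|A_i|e^{\ii Z_i}$, and Proposition \ref{bethe} shows that
\begin{equation}\label{halfint}
Q_i(E)=0\quad\Longrightarrow\quad Z_i(E)\in\pi\big(\mathbb Z+\tfrac12\big).
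\end{equation}
Wherever they are defined, the $Z_i$ are jointly continuous in $(E,M,\ell)$.

For $\mu<1$ they take a familiar form. Since $\mu(\pi-\varphi)=\pi/h$, we have $\Im\big(e^{\ii\mu(\pi-2\varphi)}+(t+t^{-1})e^{\ii\mu\varphi}\big)=\sin\pi\mu$. So \eqref{QJ} and \eqref{gamma} give
\begin{equation}\label{ZQ}
Z_i(E)=-b_i+\arg Q_i\big(-e^{\ii(\pi-2\varphi)}E\big)+\sum_jB_{ij}\arg Q_j\big(-e^{\ii\varphi}E\big),
\end{equation}
where the arguments vanish at $E=0$.

\begin{theorem}\label{main}
Let $\g$ be simple of rank $n\geq2$, and let $(M,\ell)\in\mathcal P$. Then each $Q_i$ has infinitely many zeros, and all of them are positive and simple. If they are numbered as $E_{i,0}<E_{i,1}<\cdots$, then
\begin{equation}\label{quant}
Z_i(E_{i,k})=\pi\big(k+\tfrac12\big),\qquad k=0,1,2,\ldots,
\end{equation}
and
\begin{equation}\label{BS}
\kappa m_iE_{i,k}^{\mu}=\pi\big(k+\tfrac12+\nu_i\big)+o(1),\qquad k\to\infty .
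\end{equation}
\end{theorem}

For $\mathfrak{sl}_3$ and $\ell=0$ we have $\nu_1=1/3$, and \eqref{BS} is the WKB prediction \cite[(3.22)]{DT}, including the numbering of the zeros.

For $|a|<\pi$ and $r>0$, let $\vartheta_a(r)$ be the principal argument of $1+e^{\ii a}r$. The following corollary extends to higher rank the exact quantization conditions of Voros \cite{Voros} and the uniqueness of their solution \cite{Avila}.

\begin{corollary}\label{cor}
If $M>1/(h-1)$, then for all $i$ and $k$,
\begin{equation}\label{logbethe}
\sum_{l\geq0}\vartheta_{\pi-2\varphi}\Big(\frac{E_{i,k}}{E_{i,l}}\Big)+\sum_jB_{ij}\sum_{l\geq0}\vartheta_{\varphi}\Big(\frac{E_{i,k}}{E_{j,l}}\Big)=\pi\big(k+\tfrac12\big)+b_i .
\end{equation}
If $M\geq1$, then $(E_{i,k})$ is the only family of positive numbers satisfying \eqref{logbethe} and $\kappa m_iE_{i,k}^\mu/(\pi k)\to1$. If $M\geq1$ and $b_i\leq\pi/2$, the zeros of $Q_i$ are the only positive solutions of $A_i/A_i^*=-1$.
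\end{corollary}

The proof of Theorem \ref{main} rests on two lemmas. The first controls the large zeros.

\begin{lemma}\label{large}
For every compact set $\mathcal K\subset\mathcal P$ there is $R>0$ such that, for parameters in $\mathcal K$, the zeros of $Q_i$ with $|E|\geq R$ are positive and simple. Moreover, \eqref{defZ} defines a strictly increasing function on $[R,\infty)$, and
\begin{equation}\label{Zasym}
Z_i(E)=\kappa m_iE^\mu-\pi\nu_i+o(1),\qquad E\to\infty,
\end{equation}
uniformly on $\mathcal K$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ so small that, throughout $\mathcal K$, we have $\mu\delta\leq\pi/4$ and the points $e^{\pm\ii(\pi-2\varphi)}E$ and $e^{\pm\ii\varphi}E$ lie in $|\arg\lambda|\leq\pi-\delta$ whenever $|\arg E|\leq2\delta$. By Proposition \ref{asym}, all large zeros of $Q_i$ satisfy $|\arg E|<\delta$.

The same proposition provides a branch of $\log J_j(\lambda)$ for large $\lambda$ with $|\arg\lambda|\leq\pi-\delta$, real on the positive axis. So $Z_i=(\log A_i-\log A_i^*)/(2\ii)$ is holomorphic for large $E$ with $|\arg E|<2\delta$. It satisfies \eqref{Zasym} there, because \eqref{constants} gives
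\[
b_i+(\pi-2\varphi)\nu_i+\varphi\sum_jB_{ij}\nu_j=\pi\nu_i .
\]
By Cauchy's estimate, $EZ_i'(E)=\mu\kappa m_iE^\mu+o(1)$ for $|\arg E|\leq\delta$. Hence $\Re(EZ_i')>0$ if $|\arg E|\leq\delta$ and $|E|\geq R$, with $R$ large. This quantity is the derivative of $\Im Z_i$ with respect to $\arg E$. It follows that $Z_i$ is real only on the real axis, where $Z_i'>0$. So the zeros of $\cos Z_i$ in this region are real and simple. By Proposition \ref{bethe}, the same is true for $Q_i$.
\end{proof}

The second lemma supplies a starting point. That the Bethe equations simplify at $M=1$ was noticed for $\mathfrak{sl}_3$ in \cite[Section 5]{DT}. Comparing moduli in a functional relation is the device used in \cite{DDT2} for $\mathcal{PT}$-symmetric spectra.

\begin{lemma}\label{base}
For $M=1$ and $\ell=0$, the zeros of each $Q_i$ are positive and simple, form an infinite sequence, and satisfy \eqref{quant}.
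\end{lemma}

\begin{proof}
Here $\mu=2/h<1$, $\varphi=\pi/2$, $\Omega=\ii$, $\omega^2=t$ and $\omega=e^{\ii b_i}$. The solutions of \eqref{ode} are entire in $x$, and Theorem \ref{nik} applies down to $x_0=0$. Let $r\to0$ in \eqref{scaling}. As $c^{2}$ runs over $\Sigma\setminus\{0\}$, the point $\lambda=c^h$ covers the closed right half-plane minus the origin. Since also $Q_i(0)>0$, we conclude that \emph{all zeros of all the $Q_j$ satisfy $\Re E>0$}.

Let $y_i(x,E):=e^{m_i\gamma(-E)}\tau_i(x,-E)$, which is entire in both variables. Put
\[
\widetilde Q_i(E):=-\partial_xy_i(0,E),\qquad P_i:=\prod_jQ_j^{B_{ij}}.
\]
By Theorem \ref{nik}, $\widetilde Q_i(-E)>0$ for $E>0$. By \eqref{gamma}, $m_i(\gamma(\Omega\lambda)+\gamma(\Omega^{-1}\lambda))=\sum_jB_{ij}m_j\gamma(\lambda)$, so \eqref{W} remains valid for the $y_i$. For $k=1$ and $x=0$ it becomes, with the help of \eqref{beta},
\[
t\,Q_i(E)\widetilde Q_i(-E)-Q_i(-E)\widetilde Q_i(E)=(t-t^{-1})\,m_i\,\omega P_i(\ii E).
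\]
Taking imaginary parts for real $E$ and continuing analytically, we obtain
\begin{equation}\label{HB}
Q_i(E)\widetilde Q_i(-E)=m_i\big(\omega P_i(\ii E)+\omega^{-1}P_i(-\ii E)\big).
\end{equation}

We now use the Hermite--Biehler argument. By Proposition \ref{asym}, $P_i$ has order less than one. Thus $P_i(E)=P_i(0)\prod_\zeta(1-E/\zeta)$, where every zero $\zeta$ has $\Re\zeta>0$. The product is not empty: otherwise $P_i$ would be constant, contrary to \eqref{QJ}, \eqref{gamma} and Proposition \ref{asym}. For $\Im E>0$ we have $|\zeta+\ii E|<|\zeta+\ii\overline E|$, whence
\[
|P_i(-\ii E)|<|P_i(-\ii\overline E)|=|P_i(\ii E)|.
\]
The reverse inequality holds for $\Im E<0$. So the right-hand side of \eqref{HB} has only real zeros. By Proposition \ref{basic}, the zeros of $Q_i$ are positive.

By \eqref{ZQ}, $Z_i(E)=-\pi/(2h)+\arg P_i(-\ii E)$. Hence
\[
Z_i'(E)=\sum_\zeta\frac{\Re\zeta}{|\zeta+\ii E|^2}>0,
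\]
and $Z_i$ increases from $-\pi/(2h)$ to $+\infty$, by \eqref{Zasym}. For $E>0$, formula \eqref{HB} reads $Q_i(E)\widetilde Q_i(-E)=2m_i|P_i(\ii E)|\cos Z_i(E)$. As $\widetilde Q_i(-E)>0$, the zeros of $Q_i$ are simple and are exactly the zeros of $\cos Z_i$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We follow the roots together with their quantum numbers, a familiar device in the Bethe Ansatz (cf.\ \cite{YY}). Call a point of $\mathcal P$ \emph{admissible} if, for every $i$, the zeros of $Q_i$ are positive and simple and $Z_i$ takes different values at different zeros. By Lemma \ref{base}, $(1,0)$ is admissible. Proposition \ref{basic} allows us to apply Hurwitz's theorem to the zeros of $Q_i$ as the parameters vary.

The admissible set is closed. At a limit of admissible points, all zeros are real by Hurwitz's theorem, and then positive by Proposition \ref{basic}. So the $Z_i$ are defined at the limit, and they converge locally uniformly. By \eqref{halfint}, the values of $Z_i$ at two different zeros of an admissible $Q_i$ differ by at least $\pi$. Two such zeros can therefore neither have the same limit nor have limits with the same value of $Z_i$. Hence the limit is admissible.

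The admissible set is open. Take a compact neighborhood of an admissible point $(M_0,\ell_0)$, and let $R$ be as in Lemma \ref{large}. By \eqref{Zasym} we may increase $R$ so that, at $(M_0,\ell_0)$ and for every $i$, we have $Q_i(R)\neq0$ and $Z_i(R)>Z_i(E)$ at all zeros $E<R$ of $Q_i$. Under a small change of the parameters, the finitely many zeros in $|E|<R$ remain simple. They remain real by conjugation symmetry, and hence positive. The zeros with $|E|\geq R$ are positive and simple by Lemma \ref{large}. So the $Z_i$ remain defined. By continuity, the values of $Z_i$ at the zeros below $R$ remain distinct and smaller than $Z_i(R)$. On $[R,\infty)$ the function $Z_i$ is strictly increasing. Hence all nearby points are admissible.

Since $\mathcal P$ is connected, every point is admissible.

Fix $i$ and $k\in\mathbb Z$, and let $\mathcal P_{i,k}$ be the set of parameters for which $Q_i$ has a zero $E$ with $Z_i(E)=\pi(k+\frac12)$. This set is open, by Hurwitz's theorem, \eqref{halfint} and the continuity of $Z_i$. It is also closed. Indeed, along a convergent sequence in $\mathcal P_{i,k}$, the zero in question stays bounded by \eqref{Zasym}, and it stays away from $0$ because $Q_i(0)\neq0$ at the limit. So $\mathcal P_{i,k}$ is either empty or all of $\mathcal P$. By Lemma \ref{base}, it is all of $\mathcal P$ exactly when $k\geq0$.

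Thus, at every point of $\mathcal P$, there is exactly one zero $E_{i,k}$ with $Z_i(E_{i,k})=\pi(k+\frac12)$ for each $k\geq0$, and there are no other zeros. The $E_{i,k}$ are continuous on $\mathcal P$, never coincide, and increase with $k$ at $(1,0)$. Therefore they increase with $k$ everywhere. This proves \eqref{quant}, and \eqref{BS} follows from \eqref{Zasym}. \qed

\subsection{Proof of Corollary \ref{cor}}

For $\mu<1$, Hadamard's theorem gives $Q_i(E)=Q_i(0)\prod_l(1-E/E_{i,l})$. Inserting this in \eqref{ZQ} and using \eqref{quant}, we get \eqref{logbethe}.

Let $M\geq1$, so that $\mu<1$ and $0<\varphi\leq\pi/2$. Then $\vartheta_{\pi-2\varphi}$ is nondecreasing and $\vartheta_\varphi$ is strictly increasing. Every node has a neighbor, so $Z_i$ increases strictly from $-b_i$. If $b_i\leq\pi/2$, the positive solutions of $e^{2\ii Z_i}=-1$ are therefore exactly those listed in \eqref{quant}.

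Finally, let $(E'_{i,k})$ be another positive solution of \eqref{logbethe} with the stated growth. The ratios $E'_{i,k}/E_{i,k}$ tend to $1$ as $k\to\infty$. If their supremum exceeds $1$, it is attained at some pair $(i,k)$. Then
\[
\frac{E'_{i,k}}{E'_{j,l}}\geq\frac{E_{i,k}}{E_{j,l}}\qquad\text{for all }j,l,
\]
with strict inequality for large $l$. So the left-hand side of equation $(i,k)$ in \eqref{logbethe} is strictly larger for the primed family, which is impossible. In the same way, the infimum cannot be less than $1$. \qed

\section{The scalar equation}\label{sec:scalar}

\subsection{Definitions and results}

Let $\g=\mathfrak{sl}_N$ with $N\geq3$, and let $\ell=0$ and $\eps_1=1$. Take for $e_k$ and $e_0$ the matrix units in positions $(k,k+1)$ and $(N,1)$. On $V_1=\mathbb C^N$ we have $m_1=1$ and $\psi_1=(1,\ldots,1)^T$. The subdominant solution of \eqref{ode} has the components
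\[
u_k=(-d/dx)^ky,\qquad 0\leq k\leq N-1,
\]
where $y=y(x,E)$ is the subdominant solution of \eqref{scalar}. Thus $y(0,E)=Q_1(E)$ is covered by Theorem \ref{main}. The conjecture in \cite{DT} also concerns $y''(0,E)$ for $N=3$, which is not one of the $Q_i$. The following result includes it.

\begin{theorem}\label{thm:scalar}
For all $N\geq3$, $M>0$ and $0\leq k\leq N-1$, every zero of $y^{(k)}(0,E)$ is positive.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:scalar}}

Put $p=x^{NM}-E$ and $u_N:=pu_0$, so that $u_k'=-u_{k+1}$ for $0\leq k\leq N-1$. If $E\leq0$, all the $u_k$ are positive for large $x$. They then increase as $x$ decreases, and so $u_k(0)>0$.

By conjugation symmetry, it remains to consider $\Im E<0$. Then $\theta(x):=\arg p(x)$ is a decreasing function with values in $(0,\pi)$. Let $r_k:=u_{k+1}/u_k$ for $0\leq k\leq N-1$, and read the indices of the $r_k$ modulo $N$. Since $r_k\sim x^M$ at infinity, there are continuous branches $d_k$ of $\arg r_k$ that tend to $0$. Let $(x_1,\infty)$, $x_1\geq0$, be the largest such interval on which no $u_k$ vanishes and all $|d_k|<\pi$. On it,
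\[
\sum_kd_k=\theta,\qquad d_k'=\Im r_k-\Im r_{k+1}+\delta_{k,N-1}\,\theta' .
\]

The function $\Delta:=\sum_k\max(-d_k,0)$ is locally Lipschitz, and almost everywhere
\[
\Delta'\geq\sum_{k:\,d_k<0}(\Im r_{k+1}-\Im r_k).
\]
Not all the $d_k$ are negative, since $\theta>0$. A maximal cyclic run $k,\ldots,l$ of indices with negative $d$ contributes $\Im r_{l+1}-\Im r_k\geq0$ to the sum. So $\Delta$ is nondecreasing. It is also nonnegative and tends to $0$ at infinity, and hence vanishes identically. Consequently
\begin{equation}\label{argbound}
0\leq d_k\leq\theta(0)<\pi\qquad\text{on }(x_1,\infty).
\end{equation}

Suppose that some $u_k$ vanishes at $x_1$. The solution is nontrivial and $p(x_1)\neq0$, so we can choose $k\leq N-1$ with $u_k(x_1)=0$ and $u_{k+1}(x_1)\neq0$. Then $r_k\sim-1/(x-x_1)$ as $x\downarrow x_1$, which contradicts \eqref{argbound}. Thus no $u_k$ vanishes at $x_1$. By \eqref{argbound} and the maximality of the interval, $x_1=0$. Hence $y^{(k)}(0,E)\neq0$ for all $0\leq k\leq N-1$. \qed

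\end{document}
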